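\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{dfn}{Definition}
\newtheorem{rmk}{Remark}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\rb}{\bar\rho}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}
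\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GSpin}{GSpin}

\begin{document}

\title{The generic Serre weight conjecture for unramified groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For unramified groups of every Lie type and for large $p$, we show that the Serre weights predicted by Gee--Herzig--Savitt for a generic tame $L$-parameter are exactly its crystalline weights and its Breuil--M\'ezard weights. They are also the weights of every patching functor that detects the obvious weights.

The main tool is an exact local model for crystalline deformation rings with Hodge--Tate weights beyond $p$. It shows that these rings are domains.
\end{abstract}

\maketitle

\tableofcontents

Let $G$ be a connected reductive group over $\bZ_p$ which is not a torus. As in \cite[Hypothesis 9.1.1]{GHS18}, we assume that $G$ has simply connected derived group, connected centre, and a twisting element $\eta$. This allows $\GSp_{2n}$, $\GSpin_{2n+1}$, $G_2$, $F_4$, $E_8$ and their restrictions of scalars from unramified extensions. Every unramified adjoint group is the adjoint group of such a $G$.

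Let $H\supset T$ be the dual group and dual torus, $\Lambda=X_*(T)$, $Q\subset\Lambda$ the coroot lattice, $W$ the Weyl group, and $h$ the largest Coxeter number of a simple factor. The group $W_p=W\ltimes pQ$ acts on $\Lambda$ without shift, and $\uparrow$ denotes the strong linkage order for this action. Put $|\nu|=\max_\alpha\pair{\alpha}{\nu}$, where $\alpha$ runs over the roots of $H$. We call $\nu$ \emph{$m$-deep} if no $\pair{\alpha}{\nu}$ is congruent mod $p$ to an integer in $[-m,m]$. We call it \emph{deep} if it is $m$-deep for some integer $m\ge 2|\nu|/(p-1)$.

Let $\rb$ be a semisimple mod $p$ $L$-parameter for $G_{\bQ_p}$, and let $R^\nu$ be its framed crystalline deformation ring of Hodge type $\nu$. The tame inertial parameters $\tau(\lambda,w)$ are recalled in Section \ref{sec:wach}.

\begin{thm}[Theorem \ref{thm:domain}]\label{thm:A}
Let $\nu$ be dominant and deep. Then $R^\nu\ne0$ if and only if $\rb|_{I_{\bQ_p}}\cong\tau(\lambda,w)$ for some dominant $\lambda\uparrow\nu$ and some $w\in W$. In that case $R^\nu$ is a domain.
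\end{thm}

For $\nu$ regular dominant, let $V_\nu$ be the Weyl module of $G$ of highest weight $\nu-\eta$, and let $Z^\nu$ be the cycle of the special fibre of $R^\nu$. Call $\mu$ \emph{restricted} if $0<\pair{\alpha}{\mu}\le p$ for all simple $\alpha$. The simple module of highest weight $\mu-\eta$ then restricts to a Serre weight $F_\mu$ of $G(\bF_p)$. Write the class of this simple module as $\sum_{\nu\uparrow\mu}c_{\nu,\mu}[\bar V_\nu]$, and set
$$
Z(\mu):=\sum_{\nu\uparrow\mu}c_{\nu,\mu}Z^\nu .
$$
This is the only possible value of the Breuil--M\'ezard cycle of $F_\mu$ at $\rb$. Call $\rb$ \emph{generic} if $\rb|_{I_{\bQ_p}}\cong\tau(\xi,w)$ for a $(3h-2)$-deep $\xi$ with $|\xi|\le p$.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:B}
Suppose that $\rb$ is generic and that $p$ exceeds a constant depending only on the root system. For every restricted $\mu$ the following are equivalent:
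\begin{enumerate}
\item $\rb|_{I_{\bQ_p}}\cong\tau(\lambda,w)$ for some dominant $\lambda\uparrow\mu$ and some $w\in W$;
\item $\rb$ has a crystalline lift of Hodge type $\mu$;
\item $Z(\mu)\neq0$.
\end{enumerate}
If $M_\infty$ is a patching functor for $\rb$ that detects obvious weights (Definition \ref{dfn:patch}), they are also equivalent to
\begin{enumerate}
\item[(4)] $M_\infty(F_\mu)\ne0$.
\end{enumerate}
\end{thm}

Condition (1) defines the explicit weight set of Bhatt--Gee--Kisin \cite{BGK26}. For sufficiently generic $\rb$ this is the set $W^?(\rb)$ of Herzig and Gee--Herzig--Savitt \cite{He09,GHS18}. Bhatt--Gee--Kisin prove (2)$\Rightarrow$(1) with no genericity, and we use their theorem.

The equivalence of (1)--(3) is unconditional. Condition (4) is the form that modularity of weight $F_\mu$ takes after Taylor--Wiles--Kisin patching; we do not construct patching functors here. We also do not settle the conjecture of \cite{BGK26} for non-generic parameters.

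For classical groups, Lin \cite{Lin25} describes the top-dimensional Chow group of the reduced Emerton--Gee stack, where the Breuil--M\'ezard cycles live. Feng--Le Hung \cite{FLH} construct generic Breuil--M\'ezard cycles for all our groups, using tame types. The weight part of Serre's conjecture asks which cycles pass through a given point. As far as we know, the prediction $W^?$ has been confirmed only in type A \cite{LLHLM23,LLH25} and for $\GSp_4$ \cite{Lee23,LLHL25}.

The proof in \cite{LLHLM23} has two geometric inputs. One is that the local models are unibranch, which is shown there away from a non-explicit hypersurface of parameters. The other is Boixeda Alvarez's description of the fixed points on the components of an affine Springer fibre \cite{Bo19}, which is a type A computation. Our argument has three parts.
\begin{itemize}
\item Wach modules give an exact local model for $R^\nu$: the closure of one translated flag variety in the affine Grassmannian.
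\item We find fixed points on this model by moving its parameter onto a resonant hyperplane, where an affine root subgroup acts on every component of the family. A degeneration to a cone then shows that the model is unibranch at these points.
\item We never identify individual components of the special fibre. Instead we show that the equivariant multiplicity of $Z(\mu)$ at $\rb$ is a non-zero multiple of $c_{\lambda,\mu}$, which up to sign is the value at $1$ of a Kazhdan--Lusztig polynomial.
\end{itemize}
The use of a contracting torus action to count branches comes from \cite{LLHLM23}, and the use of equivariant localization for limit cycles comes from \cite{FLH}. Degenerations of flag varieties are used for crystalline representations of weight at most $p$ in \cite{Ba23,PY26}.

\section{A guiding example}

This section is an illustration and is not used later. Take $H=\GL_2$ and $\nu=(p+j,0)$ with $5\le j\le p-5$. The only other dominant weight below $\nu$ for $\uparrow$ is $\lambda=(p,j)$.

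Write $E$ for the loop variable. To leading order, the local model is the closure of the projective line
$$
(1+E^p/p)^\theta\cdot H\cdot E^\nu
$$
in the affine Grassmannian, where $a=\pair{\alpha}{\theta}$ is a $p$-adic unit. In the chart $x_\alpha(z_0+z_1E^p)E^\nu$ its equation is $pz_1=az_0$. So the special fibre contains the line $z_0=0$, whose other end is $E^\lambda$. The whole special fibre is a chain of three lines through the fixed points
$$
(p+j,0),\qquad (p,j),\qquad (j,p),\qquad (0,p+j).
$$
These are the four semisimple inertial types that occur in weight $\nu$.

The equivariant multiplicities of the chain at these points are $1/\alpha,\,0,\,0,\,-1/\alpha$. They can be read off from the generic fibre, which has only two fixed points. The simple module has class $[\bar V_\nu]-[\bar V_\lambda]$, and the model for $\lambda$ has multiplicities $0,\,1/\alpha,\,-1/\alpha,\,0$. So the cycle of the simple module passes through all four points, and this can be seen without knowing its components.

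\section{Wach data}\label{sec:wach}

Let $\cO$ be the ring of integers of a finite extension of $\bQ_p$, enlarged when necessary, with uniformizer $\varpi$ and residue field $k$. A \emph{coefficient ring} is a complete Noetherian local $\cO$-algebra with finite residue field. Put $\fh=\operatorname{Lie}H$, $\ft=\operatorname{Lie}T$, $r=\dim T$, and let $N$ be the number of positive roots.

Since $G$ has connected centre, $\Lambda/Q$ is torsion free. A deep weight is regular, and its existence forces $p\ge2h$. We assume this inequality throughout. Thus $p\ge5$, and $\fh$ is the sum of its adjoint and abelian quotients.

Let $R^\square$ be the framed deformation ring of $\rb$. For regular $\nu$, the quotient $R^\nu$ is reduced, $\cO$-flat, and zero or equidimensional of dimension $1+\dim H+N$ \cite{BG19}.

\subsection{Coordinates}
Let $x$ be the coordinate on $\widehat\bG_m$ with $[p](x)=x^p+px$, and put $t=x^{p-1}$. The operators $\varphi=[p]$ and $\gamma=[1+p]$ act on $\bZ_p[[t]]$. Set
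$$
E=t+p,\qquad P=\varphi(E)=p+tE^{p-1},\qquad e=\gamma(E)/E,
$$
so that $\varphi(t)=tE^{p-1}$.

The automorphism $\gamma$ fixes $t=0$ with multiplier $(1+p)^{p-1}$ and fixes $E=0$ with multiplier $1+p$. Hence $\gamma(t)=t+tEu$, where $u\in\bZ_p[[t]]$ has $u(0)\equiv-1+2p \pmod{p^2}$ and $u(-p)=-1$. So $e=1+tu$, and modulo $p$
\begin{equation}\label{eq:gamma}
e=\gamma(t)/t=1-t+2t^2+\cdots,\qquad \gamma(t^{-1})=t^{-1}+1-t+O(t^2).
\end{equation}

Put $LH(B)=H(B((E)))$, $K(B)=H(B[[E]])$ and $\Gr=LH/K$. Let $X_\nu\subset\Gr_\cO$ be the Schubert scheme of $\nu$; it is reduced and flat. If $B$ is a coefficient ring, then $B[[E]]=B[[t]]$, and $K_f(B)$ denotes the kernel of reduction modulo $f$. Let $\sigma$ be the pinned automorphism of $H$ given by Frobenius. Write
$$
\phi=\sigma\circ\varphi,\qquad C^g=g^{-1}C\gamma(g).
$$

\begin{dfn}
A \emph{Wach datum} over a coefficient ring $B$ is a pair $(A,C)\in LH(B)\times K_t(B)$ with $C=\phi(C)^A$. The \emph{gauge transformation} by $g$ is $(A,C)\mapsto(\phi(g)^{-1}Ag,\,C^g)$.

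For $B\subset\bar\bZ_p$, we say that $A$ has \emph{type} $\nu$ if $A\in K(\bar\bQ_p)E^\nu K(\bar\bQ_p)$. For $B\subset\bar k$, we define $\Theta(C)\in\fh$ by $C=1-t\Theta(C)+O(t^2)$.
\end{dfn}

We use the following known facts.
\begin{enumerate}
\item[(W1)] For finite $B$, a Wach datum is an \'etale $(\varphi,\Gamma)$-module with ${}^LG$-structure. It gives an $L$-parameter once we choose a \emph{framing}, that is, a trivialization of an $H$-torsor over $B$. Conjugations between such parameters correspond bijectively to gauge transformations by elements of $H(B((t)))$ \cite{Fo90}.
\item[(W2)] Over $\bar\bZ_p$, the parameters of Wach data of type $\nu$ are exactly the crystalline parameters of Hodge type $\nu$ \cite[\S III.4]{Be04}.
\end{enumerate}
The references treat $\GL_n$, and the Tannakian formalism gives the general case. For (W2), note that Berger's tensor functor is exact away from the closed point of $\Spec\cO[[t]]$, and that $H$-torsors extend across this point \cite[Th\'eor\`eme 6.13]{CTS79}. We regard (W2) as fixing the normalization of Hodge types. Other normalizations differ by a sign or a power of $\sigma$, which does not affect any statement below.

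\begin{lem}\label{lem:sen}
Let $B\subset\bar\bZ_p$, let $A\in LH(B)$ have type $\nu$, and let $C\in K_t(B)$.

(1) If $\phi(C)^A\in K$, then its value at $E=0$ is conjugate to $\nu(1+p)$.

(2) For $\xi\in\Lambda$, we have $\phi(e^\xi)^A\in K$ if and only if $A\in P^{-\sigma\xi}HE^\nu K$ over $\bar\bQ_p$.

(3) If $(A,C)$ is a Wach datum, then the semisimple part of $\Theta(\bar C)$ is conjugate to $\nu\bmod p$.
\end{lem}

\begin{proof}
The multiplier of $\gamma$ at $t=0$ is not a root of unity. So successive approximation gives $C=1^b$ with $b\in H(\bar\bQ_p[[t]])$. Since $\varphi$ maps $\bar\bQ_p[[t]]$ to $\bar\bQ_p[[E]]$, we get $\phi(C)^A=1^{\phi(b)A}$. This lies in $K$ if and only if $\gamma$ fixes the point $\phi(b)AK$ of $\Gr$.

In a suitable uniformizer of $\bar\bQ_p[[E]]$, $\gamma$ is loop rotation by $1+p$. Its fixed points are therefore the $H$-orbits of the points $E^{\nu'}$. So the condition is $\phi(b)A\in HE^\nu K$. In that case $\phi(C)^A=(e^\nu)^g$ with $g\in K(\bar\bQ_p)$, which gives (1). Taking $b=E^\xi$ gives (2).

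(3) The element $C(-p)\in H(\bar\bZ_p)$ is $1+p\,\Theta(\bar C)$ modulo $p\fm$. A Borel subgroup containing it over $\bar\bQ_p$ extends to $\bar\bZ_p$. By (1), its image in the Cartan quotient is $(w\nu)(1+p)$ for some $w\in W$. So $\Theta(\bar C)$ lies in a Borel subalgebra and has Cartan component $w\nu$.
\end{proof}

\subsection{Tame parameters}
Let $\lambda\in\Lambda$, and let $n\in N_H(T)(\cO)$ lift $w\in W$. Put $\psi=\Ad(n^{-1})\circ\phi$. Then
$$
A=nE^\lambda,\qquad C=\prod_{i\ge0}\psi^i(e^\lambda)
$$
is a Wach datum, which we call \emph{monomial}. Its reduction satisfies $\bar C\equiv e^\lambda\pmod{t^p}$. We let $\tau(\lambda,w)$ be the restriction to inertia of the parameter of this reduction. It is the $T$-valued Kummer character of $t^{y}$, where
$$
y=(1-pw^{-1}\sigma)^{-1}\lambda\in\Lambda\otimes\bZ_{(p)} .
$$
We can now state the theorem of Bhatt--Gee--Kisin \cite[Theorem 1.2 and its version for $L$-groups]{BGK26}.
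\begin{enumerate}
\item[(W3)] If a semisimple $\rb$ has a crystalline lift of Hodge type $\nu$, then $\rb|_{I_{\bQ_p}}\cong\tau(\lambda,w)$ for some dominant $\lambda\uparrow\nu$ and some $w\in W$.
\end{enumerate}

\begin{lem}\label{lem:monomial}
If $\lambda$ is deep, then every parameter extending $\tau(\lambda,w)$ comes from a monomial datum $nt^\lambda$ with $n$ lifting $w$.
\end{lem}

\begin{proof}
We have $|y|\le|\lambda|/(p-1)$ and $y\equiv\lambda\pmod p$. Since $\lambda$ is deep, no $\pair{\alpha}{y}$ is an integer. So no root is trivial on the cyclic group $\tau(\lambda,w)(I_{\bQ_p})$. Its centralizer is connected, because $H$ has simply connected derived group, and hence equals $T$. Two extensions therefore differ by an unramified $T$-valued cocycle. All such twists are obtained by varying $n$ in $nT$.
\end{proof}

\subsection{Truncation and rigidity}
Fix a dominant $m$-deep $\mu$ with $2|\mu|\le m(p-1)$, and put $J=t^mE$. Note that $m<p/2$. If $AK\in X_\mu(B)$, then $E^{|\mu|}\Ad(A^{\pm1})$ is integral. Moreover, for $f\in\bZ_p[[t]]$ non-zero mod $p$,
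\begin{equation}\label{eq:height}
A^{-1}K_{E^{|\mu|}f}(B)\,A\subset K_f(B).
\end{equation}
To see this, lift the elements involved to a power series ring over a completed local ring of $X_\mu$. That ring is reduced and flat, so it suffices to test at $\bar\bZ_p$-points. There one uses the Cartan decomposition at $E=0$, and $A$ is regular at the other zeros of $f$.

\begin{lem}\label{lem:truncate}
The $K_J(B)$-gauge classes of Wach data with $AK\in X_\mu(B)$ correspond bijectively to the pairs $(AK_J,\ C\bmod J)$ such that $AK\in X_\mu(B)$, $C\in K_t(B)$ and $\phi(C)^A\in CK_J(B)$.
\end{lem}

\begin{proof}
We have $\varphi(Jf)=t^mE^{m(p-1)}P\varphi(f)$ and $m(p-1)\ge|\mu|+1$. By \eqref{eq:height}, the map $g\mapsto A^{-1}\phi(g)A$ sends $K_{Jf}$ into $K_{JP\varphi(f)}$. The iterates of $f\mapsto P\varphi(f)$ tend to $0$.

It follows that $C\mapsto\phi(C)^A$ has a unique fixed point in each class modulo $J$ that it preserves. It also follows that $g\mapsto A^{-1}\phi(g)^{-1}Ag$ is a bijection of $K_J(B)$. So the $K_J$-gauge orbit of $A$ is $AK_J$.
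\end{proof}

For the reduction $\bar C$ of a monomial datum of type $\lambda$, equation \eqref{eq:gamma} gives
\begin{equation}\label{eq:linear}
(\Ad(\bar C)\gamma-1)(t^jX)=-t^{j+1}(j+\ad\lambda)X+O(t^{j+2})\qquad(X\in\fh).
\end{equation}

\begin{lem}\label{lem:rigid}
(1) Let $(A,C)$ and $(A',C')$ be Wach data over $\bar k$ with $AK\in X_\nu$ and $A'K\in X_{\nu'}$. Suppose that $g\in Kt^\kappa K$ transforms the first into the second. Then $(p-1)|\kappa|\le|\nu|+|\nu'|$. Moreover, the semisimple parts of $\Theta(C)$ and $\Theta(C')$ are conjugate to $\Theta_0$ and $\Theta_0+\kappa$ for some $\Theta_0\in\ft$.

(2) If in addition $\nu=\nu'=\mu$ and both semisimple parts are conjugate to $\mu\bmod p$, then $g\in K$.

(3) Let $(\bar A,\bar C)$ be monomial of type $\lambda\in W_p\mu$. Consider two lifts of it to an Artinian $B$, both in $X_\mu(B)$. Every gauge transformation $g\in H(B((t)))$ between them with $g\equiv1\pmod{\fm_B}$ lies in $K(B)$.
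\end{lem}

\begin{proof}
(1) A gauge transformation by $K$ conjugates $\Theta(C)$, so we may assume $g=t^\kappa$. Then $t^{p\sigma\kappa}=At^\kappa A'^{-1}$. Comparing poles in the adjoint representation gives the bound.

Next, $C'=(t^{-\kappa}Ct^\kappa)e^\kappa$, and both $C$ and $C'$ lie in $K_t$. Write them in the big cell attached to $\kappa$. We see that $\Theta(C)$ and $\Theta(C')$ lie in the two opposite parabolic subalgebras defined by $\kappa$, and that their Levi components differ by $\kappa$.

(2) We have $(p\sigma-1)\kappa\in Q$. The map $p\sigma-1$ is injective on the torsion-free group $\Lambda/Q$, so $\kappa\in Q$. By (1), there are $w,w'\in W$ with
$$
w\mu+\kappa-w'\mu\in Q\cap p\Lambda=pQ .
$$
So $w\mu+\kappa\in W_p\mu$. Since $|\kappa|\le m$, this point lies in the same open alcove as $w\mu$. Hence $\kappa=0$.

(3) By induction on the length of $B$, we may assume $g=1+X$ with $X\in I\otimes\fh((t))$ and $I\fm_B=0$. Then
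$$
A'A^{-1}=1-\phi(X)+\Ad(\bar A)X .
$$
The left side has a pole of order at most $2|\mu|$ in the adjoint representation, and no pole in the abelianization. If $X$ has a pole of order $j\ge1$, it follows that $pj\le\max(2|\mu|,|\mu|+j)$. So $j\le m$.

On the other hand, $(\Ad(\bar C)\gamma-1)X$ is divisible by $t$, because $C$ and $C'$ lie in $K_t$. This contradicts \eqref{eq:linear}, since $-j+\ad\lambda$ is invertible.
\end{proof}

\section{The local model}

\begin{dfn}
For $\nu$ regular dominant and $\theta\in\Lambda$, let $M(\nu,\theta)\subset X_\nu$ be the closure of the subvariety $P^\theta HE^\nu K/K$ of the generic fibre.
\end{dfn}

This scheme is integral, projective and $T$-stable. Its generic fibre is the flag variety of $H$.

Keep $\mu$, $m$ and $J$ as above. Suppose that $\rb|_{I_{\bQ_p}}\cong\tau(\lambda,w)$ with $\lambda\uparrow\mu$ dominant. By Lemma \ref{lem:monomial}, $\rb$ comes from a framed monomial datum $(\bar A,\bar C)$, and $\bar AK=t^{w\lambda}K$. For each dominant $\nu\uparrow\mu$, choose $\xi\in W\nu$ with $\xi\equiv\lambda\pmod{pQ}$, and put
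$$
M^\nu:=M(\nu,-\sigma\xi).
$$
Let $\widehat M^\nu$ be its completion at $t^{w\lambda}$. This is empty if the point does not lie on $M^\nu$.

\begin{prop}\label{prop:model}
There are a Noetherian local formal scheme $\cY$ over $\cO$, maps $a:\cY\to\Spf R^\square$ and $b:\cY\to\Gr$, and closed formal subschemes $\cY^\nu\subset\cY$ with the following properties.

(1) $\cY^\nu$ is formally smooth and surjective over both $\Spf R^\nu$ and $\widehat M^\nu$.

(2) There is a closed $\cY_0\subset\cY_k$, independent of $\nu$, such that
$$
\cY^\nu_k=\cY_0\cap a^{-1}(\Spf R^\nu)=\cY_0\cap b^{-1}(M^\nu).
$$
\end{prop}

\begin{proof}
\emph{Step 1: the space $\cY$.} Let $\cY$ classify framed Wach data lifting $(\bar A,\bar C)$ with $AK\in X_\mu$, modulo the formal group of $K_J$. It is pro-representable and Noetherian by Lemma \ref{lem:truncate}. Let $a$ be the associated parameter, and let $b(A,C)=AK$.

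The smooth formal group of $K/K_J$ acts freely on $\cY$, because framed objects have no automorphisms. So the quotient $\cD$ is pro-representable. By (W1) and Lemma \ref{lem:rigid}(3), $\cD\to\Spf R^\square$ is a monomorphism, and hence a closed immersion.

Every $\bar\bZ_p$-point of $R^\nu$ comes from a Wach datum of type $\nu$. By Lemmas \ref{lem:sen}(3) and \ref{lem:rigid}(2), an element of $K$ carries its framed reduction to $(\bar A,\bar C)$. So the point lies on $\cD$. As $R^\nu$ is reduced and flat, $\Spf R^\nu\subset\cD$.

\emph{Step 2: a normal form.} Choose $T\cong\bG_m^r$. Call $C\in K_t(B)$ \emph{normalized} if
$$
C\equiv e^\xi(1+t\vartheta)\pmod J\qquad\text{for some }\vartheta\in\ft\otimes\fm_B .
$$
The element $\bar C$ is normalized, because $e^p\equiv1\pmod{(p,t^p)}$. We need two facts.
\begin{enumerate}
\item[(N1)] If $I\fm_B=0$ and $C$ is normalized modulo $I$, then $C^g$ is normalized for some $g\in K(B)$ with $g\equiv1\pmod I$.
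\item[(N2)] If $B\subset\bar\bZ_p$, $C$ is normalized and $C(-p)$ is conjugate to $\nu(1+p)$, then $\vartheta=0$.
\end{enumerate}
For (N1), apply \eqref{eq:linear} successively for $0\le j<m$. The operator $j+\ad\lambda$ is invertible, except on $\ft$ when $j=0$, and that part is absorbed by $\vartheta$.

For (N2), we have $\xi(1+p)\cdot(1-p\vartheta)=(w'\xi)(1+p)$ for some $w'\in W$. Reducing modulo $p\fm_B$ gives $w'\xi-\xi\in Q\cap p\Lambda=pQ$. The stabilizer of $\xi$ in $W_p$ is trivial, so $w'=1$ and $\vartheta=0$.

Let $\cY_\xi\subset\cY$ be the locus where $C\equiv e^\xi\pmod J$. Its special fibre $\cY_0$ does not depend on $\nu$.

\emph{Step 3: the Galois side.} By (N1), the locus in $a^{-1}(\Spf R^\nu)$ where $C$ is normalized is formally smooth over $R^\nu$. So it is reduced and flat. By Lemma \ref{lem:sen}(1) and (N2), $\vartheta$ vanishes on it. Hence this locus is $\cY_\xi\cap a^{-1}(\Spf R^\nu)$.

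\emph{Step 4: the Grassmannian side.} If $AK\in M^\nu(B)$, then $\phi(e^\xi)^A\in K_t(B)$. Indeed, this can be tested at $\bar\bZ_p$-points, where it follows from Lemma \ref{lem:sen}(2) and from $\gamma(A)=A$ at $t=0$.

Consider the lifts $AK_J$ of $\bar AK_J$ such that $AK\in\widehat M^\nu$ and $\phi(e^\xi)^A$ is normalized. Replacing $A$ by $Ag$ replaces $\phi(e^\xi)^A$ by its transform under $g$. So by (N1), this space is formally smooth over $\widehat M^\nu$, and hence reduced and flat. Again $\vartheta$ vanishes on it. After adding framings, Lemma \ref{lem:truncate} identifies it with $\cY_\xi\cap b^{-1}(M^\nu)$.

The two closed subschemes of $\cY_\xi$ in Steps 3 and 4 are reduced and flat. By (W2), \eqref{eq:height} and Lemma \ref{lem:sen}(2), the $\bar\bZ_p$-points of each are the points of $\cY_\xi$ of type $\nu$. So they are equal, and we call them $\cY^\nu$.
\end{proof}

\section{The degeneration problem I: fixed points}

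In this section we work over $\bar k$, so $E=t$. Put $v=t^p$. Let $\nu$ be regular dominant with $l:=|\nu|<p^2$.

For $\xi\in\Lambda$, let $U_\xi\subset\Gr$ be the translate by $E^\xi$ of the open cell $L^{--}H\cdot K/K$. The action
$$
s*gK=\xi(s)^{-1}g(sE)K
$$
of $\bG_m$ contracts $U_\xi$ to $E^\xi$ as $s\to\infty$. These definitions also make sense over $\cO$.

A point $gK\in X_\nu$ gives a lattice $\cL=\Ad(g)\fh[[E]]$. We view it as a subspace of
$$
V=E^{-l}\fh[[E]]/E^l\fh[[E]] .
$$
For $i\in\bZ/p$, let $\pr_i$ be the projection of $V$ onto the terms of degree $i$ mod $p$. For $\Theta\in\ft$, put
$$
\nabla_\Theta=v\,(v\partial_v-\ad\Theta)\circ\pr_0 .
$$

\begin{dfn}
Let $\cF_\Theta\subset X_\nu$ be the closed subscheme where $\cL$ is stable under all $\pr_i$ and under $\nabla_\Theta$. A pair of roots $\pm\alpha$ is \emph{resonant} for $\Theta$ if $\alpha(\Theta)$ is the image of an integer in $[-l/p,\,l/p]$.
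\end{dfn}

This is a deformed affine Springer fibre in the sense of \cite{LLHLM23}, placed inside the $\mu_p$-fixed locus studied in \cite{BGK26}. The next lemma is the usual count on Iwahori orbits.

\begin{lem}\label{lem:dim}
$\dim\cF_\Theta$ is at most $N$ plus the number of resonant pairs.
\end{lem}

\begin{proof}
The scheme $\cF_\Theta$ is $T$-stable, and the cocharacter $\xi$ contracts the Iwahori orbit of $t^\xi$ to $t^\xi$. So it suffices to bound the tangent space at $t^\xi$ of the intersection of $\cF_\Theta$ with this orbit.

A tangent vector has the form $X=\sum z_{\alpha,j}t^je_\alpha$, with $0\le j<\pair{\alpha}{\xi}$. The deformed lattice contains $Y+\epsilon[X,Y]$ for all $Y\in\ft$. Applying $\pr_i$ for $i\neq0$ shows that $z_{\alpha,j}=0$ when $p\nmid j$. Applying $\nabla_\Theta$ shows that
$$
(i-\alpha(\Theta))\,z_{\alpha,pi}=0\qquad\text{whenever }p(i+1)<\pair{\alpha}{\xi}.
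$$
So each pair $\pm\alpha$ contributes at most one free coordinate, or at most two if it is resonant.
\end{proof}

For $\Theta\in\ft$ and $\pi\neq0$, the binomial series defines an element $(1+v/\pi)^\Theta$ of $T(\bar k[v]/v^p)$. It acts on $X_\nu$, because $l<p^2$.

\begin{prop}\label{prop:fixed}
Suppose that $\Theta$ has no resonant pair. Let $\lambda\uparrow\nu$ be dominant and let $w\in W$. Then $(1+v/\pi)^\Theta Ht^\nu K/K$ meets $U_{w\lambda}$ for every $\pi\ne0$.
\end{prop}

\begin{proof}
\emph{Step 1: the universal family.} Let $\cZ\subset\ft\times\bA^1\times X_\nu$ be the closure of
$$
\{(\Theta,\ \pi,\ (1+v/\pi)^\Theta gt^\nu K)\ :\ \Theta\in\ft,\ \pi\ne0,\ g\in H\}.
$$
It is irreducible of dimension $r+1+N$, and over $\pi\neq0$ it equals the displayed family.

The lattice of $gt^\nu$ is stable under all $\pr_i$ and under $v\partial_v\circ\pr_0$. Conjugating, we find that the lattices of the family are stable under all $\pr_i$ and under
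$$
\big((\pi+v)v\partial_v-v\ad\Theta\big)\circ\pr_0 .
$$
The truncation at $v^p$ is harmless here, since $\cL$ is a Lie algebra containing $v^p\fh[[t]]$. Hence the fibre of $\cZ$ over $(\Theta,0)$ lies in $\cF_\Theta$.

Say that $\xi\in\Lambda$ is \emph{reached} if $\cZ$ meets $\ft\times\bA^1\times U_\xi$. The intersection then dominates $\ft$. The action $(\Theta,\pi,z)\mapsto(\Theta,s^{-p}\pi,s*z)$ preserves $\cZ$. Letting $s\to\infty$, we see that $\xi$ is reached if and only if
$$
\ft\times\{0\}\times\{t^\xi\}\subset\cZ .
$$
Clearly every element of $W\nu$ is reached.

\emph{Step 2: reflection.} Suppose that $\xi$ is reached, that $\alpha$ is a root, and that $0\le pj<\pair{\alpha}{\xi}$. We claim that
$$
\xi'=\xi-(\pair{\alpha}{\xi}-pj)\,\alpha^\vee
$$
is reached.

Let $\ft'\subset\ft$ be the hyperplane $\alpha(\Theta)=j$. Let $\bG_a$ act on $\ft'\times\bA^1\times X_\nu$ by
$$
c\cdot(\Theta,\pi,z)=\big(\Theta,\ \pi,\ x_\alpha(c(\pi+v)^j)\,z\big).
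$$
Choose an irreducible component $\cZ'$ of $\cZ|_{\ft'}$ containing $\ft'\times\{0\}\times\{t^\xi\}$. It has dimension $r+N$. We show that it is $\bG_a$-stable.

Suppose first that $\cZ'$ meets $\pi\ne0$. Then it is the closure of the family over $\ft'\times\bG_m$. That family is stable, because $x_\alpha(c(\pi+v)^j)$ is the conjugate of $x_\alpha(c\pi^j)\in H$ by $(1+v/\pi)^\Theta$.

Suppose next that $\cZ'$ lies in $\pi=0$. For $\Theta\in\ft'$, the operator $\Ad x_\alpha(cv^j)$ commutes with all $\pr_i$ and with $\nabla_\Theta$. So the closure of $\bG_a\cdot\cZ'$ is irreducible, dominates $\ft'$, and has its fibres in the schemes $\cF_\Theta$. Since $p\ge5$, no root other than $\pm\alpha$ is constant on $\ft'$. So a general $\Theta\in\ft'$ has just one resonant pair. By Lemma \ref{lem:dim}, the closure has dimension at most
$$
(r-1)+(N+1)=\dim\cZ' .
$$
It therefore equals $\cZ'$.

In both cases $\cZ'$ contains the curve $x_\alpha(cv^j)t^\xi K$ over $\pi=0$. This curve tends to $t^{\xi'}$ as $c\to\infty$, which proves the claim.

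\emph{Step 3: conclusion.} By the theorem of Ye and Wang \cite[Appendix A]{GHS18}, $\nu$ is joined to $\lambda$ by a decreasing chain of dominant weights in which each step is a reflection of $W_p$. As both ends of a step are dominant, the step has the form treated in Step 2. So does its translate by $w$. Hence $w\lambda$ is reached.

Now take the given $\Theta$. The fibre $\cZ_\Theta\subset\bA^1\times X_\nu$ contains $(0,t^{w\lambda})$, and all its components have dimension at least $N+1$. By Lemma \ref{lem:dim}, none of them lies in $\pi=0$. So $\cZ_\Theta$ meets $\{\pi\}\times U_{w\lambda}$ for some $\pi\ne0$. By loop rotation it does so for all $\pi\ne0$.
\end{proof}

\section{The degeneration problem II: branches}

Let $\nu$ be dominant and $m$-deep with $2|\nu|\le m(p-1)$. Let $\theta\in\Lambda$ be $m$-deep, and put $M=M(\nu,\theta)$. The image $\bar\theta\in\ft_k$ has no resonant pair.

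Let $d$ be the ramification index of $\cO$, and put
$$
\cR=\cO[s,y]/(s^py-\varpi),\qquad \pi=p/s^{pd}\in\cO^\times y^d .
$$
Let $\cM\subset X_\nu\times\Spec\cR$ be the closure of the image of $M\times\bG_m$ under the loop rotation $E\mapsto s^dE$. It is integral of dimension $N+2$. Let $\cM_0$ be the divisor $s=0$, a scheme over $k[y]$.

\begin{lem}\label{lem:node}
The fibre of $\cM$ over $s=y=0$ lies in $\cF_{\bar\theta}$.
\end{lem}

\begin{proof}
Define $V$ over $\bZ_p$ as before. Put $c=\varphi(e)^{-\theta}$ and
$$
D=t^{-1}(\Ad(c)\gamma-1).
$$
This is an endomorphism of $V$ which preserves the $E$-adic filtration. It also preserves the lattices of the generic fibre of $M$, because $c\,\gamma(P^\theta)=P^\theta$ and $t$ is a unit in $\bQ_p[[E]]$.

On the graded piece of degree $j$, $D$ acts by $(1-(1+p)^j)/p\equiv-j\pmod p$. Let $\varepsilon_i\in\bZ_p[D]$ be the idempotent for the residual eigenvalue $-i$. Then $\varepsilon_i$ is $\pr_i$ plus terms of positive degree. We claim that modulo $p$
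\begin{equation}\label{eq:symbol}
D\varepsilon_0=-\nabla_{\bar\theta}+(\text{terms of degree}>p).
\end{equation}

Work modulo $p$. Let $f=v^iX$ with $X\in\fh$, and put $g=(\Ad(c)\gamma-1)f$. We have $c=1+v\theta+\cdots$ and $\gamma(v)=v-v^2+\cdots$, and both are series in $v$. So $g$ is a series in $v$, and
$$
g=-\nabla_{\bar\theta}f+O(v^{i+2}),\qquad(\Ad(c)\gamma-1)g=O(v^{i+2}).
$$
By \eqref{eq:gamma}, $(\Ad(c)\gamma-1)(t^{-1}g)=(1-t)g+O(t^2v^{i+1})$. So $f'=f-t^{-1}g$ satisfies $Df'=g+O(tv^{i+1})$, and hence
$$
D\varepsilon_0f'=-\nabla_{\bar\theta}f+O(tv^{i+1}).
$$
The element $\varepsilon_0f'$ has leading term $f$. So these elements span $\varepsilon_0V$ compatibly with the filtration, and \eqref{eq:symbol} follows.

Conjugation by $E\mapsto s^dE$ multiplies the degree $j$ part of an operator by $s^{dj}$. The conjugate of $\varepsilon_i$ therefore specializes to $\pr_i$ at $s=0$. By \eqref{eq:symbol}, the parts of $D\varepsilon_0$ of degree less than $p$ are divisible by $p=s^{pd}\pi$. So $s^{-pd}$ times the conjugate of $D\varepsilon_0$ has entries in $\cR$, and it specializes to $-\nabla_{\bar\theta}$ at $s=y=0$. These operators preserve $\cL$ generically on $\cM$, and hence everywhere.
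\end{proof}

\begin{lem}\label{lem:cone}
$\cM_0$ is irreducible and generically reduced. Over $y\ne0$ it is the family $(1+v/\pi)^{\bar\theta}Ht^\nu K/K$.
\end{lem}

\begin{proof}
The element
$$
P(s^dE)/p=1-s^{d(p-1)}E^{p-1}+E^p/\pi
$$
is a unit of $\cR[1/y][[E]]$. So over $y\ne0$, the scheme $\cM$ is the translate of the constant flag variety $HE^\nu K/K$ by $(P(s^dE)/p)^\theta$. Setting $s=0$ gives the second statement, and that family is smooth and irreducible.

Every component of the Cartier divisor $\cM_0$ has dimension $N+1$. By Lemmas \ref{lem:node} and \ref{lem:dim}, none lies over $y=0$.
\end{proof}

\begin{prop}\label{prop:unibranch}
Let $\lambda\uparrow\nu$ be dominant and let $\xi\in W\lambda$. Then $t^\xi\in M$, and the completed local ring of $M$ at $t^\xi$ is a domain.
\end{prop}

\begin{proof}
The contracting action grades the coordinate ring $B=\bigoplus_{j\ge0}B_j$ of the affine scheme $X_\nu\cap U_\xi$, with $B_0=\cO$. Put
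$$
\Fil^iB=\sum_{pa+dj\ge i}\varpi^aB_j .
$$
Then $\Fil^1B$ is the maximal ideal of $t^\xi$, and the filtration defines the adic topology of this ideal. The extended Rees algebra $\bigoplus_{i\in\bZ}\Fil^iB\,s^{-i}$ is isomorphic to $B\otimes_\cO\cR$, by sending $f\in B_j$ to $fs^{-dj}$.

Give the coordinate ring $S$ of $M\cap U_\xi$ the quotient filtration. Its Rees algebra is the coordinate ring of the closure of $s^d*(M\cap U_\xi)$. This closure is $\cM\cap U_\xi$, because $M$ is $T$-stable. Thus
$$
\Spec\gr S=\cM_0\cap U_\xi .
$$
This is non-empty by Lemma \ref{lem:cone} and Proposition \ref{prop:fixed}. So $S/\Fil^1S\ne0$, which means $t^\xi\in M$.

The completion $\widehat S$ is reduced and equidimensional of dimension $N+1$, by excellence, and $\gr\widehat S=\gr S$. Let $\mathfrak p$ be a minimal prime of $\widehat S$. Then $\gr(\widehat S/\mathfrak p)$ has dimension $N+1$. So the component of the Rees scheme of $\widehat S$ defined by $\mathfrak p$ contains the generic point of $\Spec\gr S$.

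By Lemma \ref{lem:cone}, the maximal ideal of the Rees scheme at that point is generated by the non-zero-divisor $s$. The local ring there is therefore a discrete valuation ring. Hence $\mathfrak p$ is unique.
\end{proof}

\begin{thm}\label{thm:domain}
Let $\rb$ be semisimple and let $\nu$ be dominant and deep. Then $R^\nu\ne0$ if and only if $\rb|_{I_{\bQ_p}}\cong\tau(\lambda,w)$ for some dominant $\lambda\uparrow\nu$ and some $w\in W$. In that case $R^\nu$ is a domain.
\end{thm}

\begin{proof}
The condition is necessary by (W3). If it holds, apply Proposition \ref{prop:model} with $\mu=\nu$, and Proposition \ref{prop:unibranch}. They show that a power series ring over $R^\nu$ is isomorphic to a power series ring over a non-zero domain.
\end{proof}

\section{Equivariant multiplicities}

\begin{prop}\label{prop:independent}
Let $\mu$ be dominant and deep, and suppose that $\rb|_{I_{\bQ_p}}\cong\tau(\lambda,w)$ with $\lambda\uparrow\mu$ dominant. If integers $n_\nu$, indexed by the dominant $\nu\uparrow\mu$, satisfy $\sum_\nu n_\nu Z^\nu=0$, then $n_\lambda=0$.
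\end{prop}

\begin{proof}
Pullback along a formally smooth map of complete local rings matches irreducible components and their multiplicities. By Proposition \ref{prop:model}(2), the pullbacks for different $\nu$ are all taken along the same two maps out of $\cY_0$. So the relation gives $\sum n_\nu[\cY^\nu_k]=0$, and then $\sum n_\nu[\widehat M^\nu_k]=0$. Therefore the support of the $T$-invariant cycle $\sum n_\nu[M^\nu_k]$ on $X_{\mu,k}$ does not contain $t^{w\lambda}$.

The torus $T$ has finitely many fixed points on $X_{\mu,k}$. Their classes form a basis of the equivariant Chow group after extending scalars to the fraction field of $\operatorname{Sym}X^*(T)$ \cite{Br97,EdG98}. Let $\epsilon$ be the coefficient of $[t^{w\lambda}]$. Applying the same theorem to the support of a cycle, we see that $\epsilon$ kills every invariant cycle whose support misses $t^{w\lambda}$.

The generic fibre of $M^\nu$ is a flag variety with fixed points $E^{w'\nu}$, $w'\in W$. Its class is the sum of these points, each divided by the product of its tangent weights. Specialization is linear over $\operatorname{Sym}X^*(T)$, so
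$$
[M^\nu_k]=\sum_{w'\in W}\frac{\pm[t^{w'\nu}]}{\prod_{\alpha>0}\alpha}.
$$
Hence $\epsilon([M_k^\nu])$ is non-zero exactly when $\nu=\lambda$. It follows that $n_\lambda=0$.
\end{proof}

\begin{lem}\label{lem:KL}
There is a constant $p_0$, depending only on the root system, with the following property. If $p\ge p_0$, if $\mu$ is restricted and $0$-deep, and if $\lambda\uparrow\mu$ is dominant, then $c_{\lambda,\mu}\ne0$.
\end{lem}

\begin{proof}
Write $\mu=y\mu_0$ and $\lambda=z\mu_0$, with $y,z\in W_p$ and $\mu_0$ in the fundamental alcove. For large $p$, Lusztig's character formula holds for all restricted weights; see \cite{AJS94}, and \cite{Fi12} for an explicit bound. It states that
$$
c_{\lambda,\mu}=(-1)^{\ell(y)+\ell(z)}P_{w_0z,w_0y}(1).
$$
Each step in a dominant chain from $\mu$ down to $\lambda$ is a reflection towards the fundamental alcove. So $w_0z\le w_0y$ in the Bruhat order. The Kazhdan--Lusztig polynomial then has constant term $1$ and non-negative coefficients \cite{KL80}.
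\end{proof}

\section{The generic Serre weight conjecture}

The following axioms are a weak form of those in \cite[\S4]{GHS18} and \cite[\S6.2]{LLHLM23}. We make no assumption on generic ranks.

\begin{dfn}\label{dfn:patch}
Let $R^p$ be a flat coefficient ring with residue field $k$. A \emph{patching functor} for $\rb$ is an exact $\cO$-linear functor $M_\infty$ from finite $\cO$-modules with a continuous $G(\bZ_p)$-action to finite $R^\square\widehat\otimes_\cO R^p$-modules, with the following property. For each regular dominant $\nu$, the module $M_\infty(V_\nu)$ is either zero or a maximal Cohen--Macaulay module over $R^\nu\widehat\otimes_\cO R^p$.

It \emph{detects obvious weights} if $M_\infty(V_\lambda)\ne0$ whenever $\lambda$ is dominant and deep and $\rb|_{I_{\bQ_p}}\cong\tau(\lambda,w)$ for some $w$.
\end{dfn}

For such a $\lambda$, Lemma \ref{lem:monomial} gives a crystalline lift $nE^\lambda$ of $\rb$ which becomes torus-valued over an unramified extension. So the last condition is a special case of asking that $M_\infty$ be supported at potentially diagonalizable points.

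\begin{thm}\label{thm:main}
Let $p\ge p_0$, let $\rb$ be semisimple, and let $\mu$ be restricted. Suppose that $\mu$ is $(2h-2)$-deep or that $\rb$ is generic. Then conditions (1)--(3) of Theorem \ref{thm:B} are equivalent. They are equivalent to (4) for every patching functor that detects obvious weights.
\end{thm}

\begin{proof}
Each of (2), (3) and (4) implies that $R^\nu\ne0$ for some dominant $\nu\uparrow\mu$. For (4), use that $F_\mu$ is a subquotient of $V_\mu$. So each of them implies (1), by (W3). Now assume (1), and fix $\lambda$ and $w$.

\emph{Step 1: $\mu$ is deep.} Suppose that $\rb$ is generic, with $\xi$ as in the definition. By Lemma \ref{lem:monomial}, the parameter of a monomial datum $nt^\lambda$, with $n$ lifting $w$, also comes from a monomial datum of type $\xi$. Lemma \ref{lem:rigid}(1) gives $\kappa$ with
$$
|\kappa|\le\frac{p(h-1)+p}{p-1}<h+1
$$
such that $\lambda$ is congruent mod $p$ to an element of $W(W\xi+\kappa)$. So $\lambda$ is $(2h-2)$-deep, and hence so is $\mu$.

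Thus $\mu$ is $(2h-2)$-deep in all cases. Then $|\mu|\le(p-1)(h-1)$, so $\mu$ and all dominant $\nu\uparrow\mu$ are deep.

\emph{Step 2: the local statements.} Theorem \ref{thm:domain} gives (2). Proposition \ref{prop:independent} and Lemma \ref{lem:KL} give (3).

\emph{Step 3: patching.} Choose $\underline x$ in $R^p$ such that $(\varpi,\underline x)$ is a system of parameters. For a finite $k[G(\bF_p)]$-module $U$, the Koszul homology groups $H_i(\underline x,M_\infty(U))$ are finite $R^\square/\varpi$-modules. Their supports have dimension at most $\dim H+N$, because every simple $U$ is a subquotient of some $V_\nu$. Let $Z_\infty(U)$ be the alternating sum of their cycles in that dimension. It is additive in $U$.

Let $\nu\uparrow\mu$ be dominant, and suppose that $M_\infty(V_\nu)\ne0$. The sequence $(\varpi,\underline x)$ is regular on this module, and $M_\infty(V_\nu)/\underline x$ is a maximal Cohen--Macaulay $R^\nu$-module. By Theorem \ref{thm:domain}, $R^\nu$ is a domain. So this module has a generic rank $d_\nu>0$, and the cycle of its reduction modulo $\varpi$ is $d_\nu Z^\nu$. Put $d_\nu=0$ if $M_\infty(V_\nu)=0$. Then $Z_\infty(\bar V_\nu)=d_\nu Z^\nu$ for all these $\nu$, and
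$$
Z_\infty(F_\mu)=\sum_{\nu\uparrow\mu}c_{\nu,\mu}\,d_\nu\,Z^\nu .
$$
We have $d_\lambda\ne0$ because $M_\infty$ detects obvious weights, and $c_{\lambda,\mu}\ne0$ by Lemma \ref{lem:KL}. By Proposition \ref{prop:independent}, the sum is non-zero. Hence $M_\infty(F_\mu)\ne0$.
\end{proof}

\begin{rmk}
The bound $p\ge p_0$ is used only to know that $c_{\lambda,\mu}\ne0$. It plays no role in Theorem \ref{thm:domain} or in the equivalence of (1) and (2).
\end{rmk}

\begin{thebibliography}{LLHLM23}

\bibitem[AJS94]{AJS94} H.~H. Andersen, J.~C. Jantzen and W. Soergel, \emph{Representations of quantum groups at a $p$th root of unity and of semisimple groups in characteristic $p$: independence of $p$}, Ast\'erisque 220 (1994).

\bibitem[Ba23]{Ba23} R. Bartlett, \emph{Cycles relations in the affine grassmannian and applications to Breuil--M\'ezard for $G$-crystalline representations}, arXiv:2305.06455.

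\bibitem[Be04]{Be04} L. Berger, \emph{Limites de repr\'esentations cristallines}, Compos. Math. 140 (2004).

\bibitem[BG19]{BG19} R. Bellovin and T. Gee, \emph{$G$-valued local deformation rings and global lifts}, Algebra Number Theory 13 (2019).

\bibitem[BGK26]{BGK26} B. Bhatt, T. Gee and M. Kisin, \emph{Reduction modulo $p$ of crystalline Galois representations via $\mu_p$-equivariance}, arXiv:2607.08660.

\bibitem[Bo19]{Bo19} P. Boixeda Alvarez, \emph{Fix points and components of equivalued affine Springer fibers}, preprint (2019).

\bibitem[Br97]{Br97} M. Brion, \emph{Equivariant Chow groups for torus actions}, Transform. Groups 2 (1997).

\bibitem[CTS79]{CTS79} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{Fibr\'es quadratiques et composantes connexes r\'eelles}, Math. Ann. 244 (1979).

\bibitem[EdG98]{EdG98} D. Edidin and W. Graham, \emph{Localization in equivariant intersection theory and the Bott residue formula}, Amer. J. Math. 120 (1998).

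\bibitem[Fi12]{Fi12} P. Fiebig, \emph{An upper bound on the exceptional characteristics for Lusztig's character formula}, J. Reine Angew. Math. 673 (2012).

\bibitem[FLH]{FLH} T. Feng and B.~V. Le Hung, \emph{Mirror symmetry and the Breuil--M\'ezard conjecture}, arXiv:2310.07006.

\bibitem[Fo90]{Fo90} J.-M. Fontaine, \emph{Repr\'esentations $p$-adiques des corps locaux I}, The Grothendieck Festschrift II, Birkh\"auser (1990).

\bibitem[GHS18]{GHS18} T. Gee, F. Herzig and D. Savitt, \emph{General Serre weight conjectures}, J. Eur. Math. Soc. 20 (2018).

\bibitem[He09]{He09} F. Herzig, \emph{The weight in a Serre-type conjecture for tame $n$-dimensional Galois representations}, Duke Math. J. 149 (2009).

\bibitem[KL80]{KL80} D. Kazhdan and G. Lusztig, \emph{Schubert varieties and Poincar\'e duality}, Proc. Sympos. Pure Math. 36 (1980).

\bibitem[Lee23]{Lee23} H. Lee, \emph{Emerton--Gee stacks, Serre weights, and Breuil--M\'ezard conjectures for $\GSp_4$}, preprint (2023).

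\bibitem[Lin25]{Lin25} Z. Lin, \emph{The topological Breuil--M\'ezard conjecture for classical groups}, arXiv preprint (August 2025).

\bibitem[LLH25]{LLH25} D. Le and B.~V. Le Hung, \emph{The weight part of Serre's conjecture over CM fields}, arXiv:2501.02382.

\bibitem[LLHL25]{LLHL25} D. Le, B.~V. Le Hung and H. Lee, \emph{Serre weight conjectures for $\GSp_4$}, arXiv:2510.04805.

\bibitem[LLHLM23]{LLHLM23} D. Le, B.~V. Le Hung, B. Levin and S. Morra, \emph{Local models for Galois deformation rings and applications}, Invent. Math. 231 (2023).

\bibitem[PY26]{PY26} D. Pham and S. Yin, \emph{On some new cases of the Breuil--M\'ezard conjecture for $\check G$-crystalline representations}, arXiv:2612.15926.

\end{thebibliography}

\end{document}
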